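\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dimension}{\mathrm{dim_H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wK}{\widetilde{K}}
\newcommand{\sv}{\mathrm{sv}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Hausdorff Dimension of the Critical Locus]{Hausdorff Dimension of the
Critical Locus for One-Frequency Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the phase diagram of Schr\"odinger operators with an analytic
one-frequency potential. We prove that for every irrational frequency and a
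typical potential, the critical points of the coupling--energy plane form a set
of Hausdorff dimension at most $1/\mu\le 1/2$, where $\mu$ is the irrationality
exponent of the frequency. For Liouville frequencies the dimension is zero.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Fix an irrational $\alpha$ and $\rho>0$. Let $\B$ be the Banach space
of $1$-periodic functions which are holomorphic in $|\Im x|<\rho$ and continuous
up to the boundary, and let $\B_\R$ consist of those which are real on
$\T=\R/\Z$. A potential $v\in\B_\R$ and a phase $x\in\T$ define an operator on
$\ell^2(\Z)$,
\begin{equation}\label{eq:op}
(H_{v,x}\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\alpha)\psi(n).
\end{equation}
The choice $v=2\lambda\cos 2\pi x$ gives the almost Mathieu operator.

For $v\in\B$ and $|y|<\rho$, the Lyapunov exponent at energy zero is
\[
L(v,y)=\lim_{n\to\infty}\frac1n\int_{\T+iy}
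\log\|A_v(x+(n-1)\alpha)\cdots A_v(x)\|\,dx,\quad
A_v=\begin{pmatrix}-v&-1\\1&0\end{pmatrix}.
\]
Other energies are reached by replacing $v$ with $v-E$. In Avila's global theory
\cite{Av}, an energy $E$ in the spectrum is \emph{supercritical} if
$L(v-E,0)>0$, \emph{subcritical} if $L(v-E,y)=0$ for all small $y$, and
\emph{critical} otherwise. In the last case $L(v-E,y)=2\pi j|y|$ for small $y$,
where the integer $j\geq1$ is called the acceleration. We say that $v$ itself is
critical if $E=0$ is a critical energy for $v$.

The main theorem of \cite{Av} states that a typical potential has no critical
energies. Here ``typical'' has the following meaning. Fix $\gamma_k>0$ with
$\sum\gamma_ke^{2\pi\rho k}<\infty$, and let
\[
w(x)=\sum_{k\geq1}\gamma_k(\xi_k\cos2\pi kx+\xi_k'\sin2\pi kx),
\]
where $\xi_k,\xi_k'$ are independent and uniform in $[-1,1]$. Then for every
$v\in\B_\R$, the potential $v+w$ has no critical energies for almost every $w$.

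Critical energies cannot be avoided once the coupling is allowed to vary. For
non-constant $v$, the spectrum for $\lambda v$ is subcritical when $\lambda$ is
small and supercritical when $\lambda$ is large \cite{SS}, and both regimes are
relatively open. Every level curve of the integrated density of states in the
$(\lambda,E)$-plane therefore contains a critical point. These uncountably many
points are where the metal--insulator transition takes place, and one would like
to know the size of the set that they form.

Let $\mu=\mu(\alpha)\in[2,\infty]$ be the irrationality exponent of $\alpha$,
the supremum of all $a$ for which $|\alpha-p/q|<q^{-a}$ has infinitely many
solutions. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\alpha$ be irrational and $v\in\B_\R$. For almost every $w$,
\[
\dimension\{(\lambda,E)\in\R^2:\ E\text{ is critical for }\lambda(v+w)\}
\leq\frac1{\mu(\alpha)}\leq\frac12 .
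\]
More generally, let $v_\lambda\in\B_\R$ and $a_\lambda\in\R\setminus\{0\}$ depend
real-analytically on $\lambda$ in an open subset of $\R^k$. For almost every
$w$, the set of $(\lambda,E)$ such that $E$ is critical for
$v_\lambda+a_\lambda w$ has Hausdorff dimension at most $k-1+1/\mu(\alpha)$, and
it is empty if $k=0$.
\end{theorem}

In other words, the critical locus has codimension at least $2-1/\mu\geq3/2$.
The case $k=0$ is Avila's theorem, which is obtained here without
renormalization or KAM theory.

\vspace{2mm}
The dimension estimates in the literature concern explicit models. For the almost
Mathieu operator the critical set is $\{\pm1\}\times\Sigma_\alpha$, where
$\Sigma_\alpha$ is the spectrum at $\lambda=1$. Last \cite{La} proved that
$\dimension\Sigma_\alpha\leq1/2$ for a dense $G_\delta$ set of frequencies, and
Last--Shamis \cite{LS} found a dense $G_\delta$ set on which the dimension is
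zero. Avila--Last--Shamis--Zhou \cite{ALSZ} showed that it is zero whenever
$\beta(\alpha)=\limsup q_n^{-1}\log q_{n+1}>0$, where $q_n$ are the continued
fraction denominators. The bound $1/2$ for all irrational $\alpha$ is due to
Becker--Jitomirskaya--Krasovsky \cite{BJK}, who also treated the extended Harper
model \cite{BJK2}. In the other direction, $\dimension\Sigma_\alpha>0$ for a
dense set of frequencies by Helffer--Liu--Qu--Zhou \cite{HLQZ}, and for almost
every frequency by Qu--Wang \cite{QW}.

For general analytic potentials, Avila \cite{Av} proved that the critical locus
lies in countably many analytic hypersurfaces and has measure zero inside them.
The second step relies on \cite{AFK} and gives no information on dimension. In
particular, the exceptional couplings for a typical potential were known only to
have measure zero. Projecting to the $\lambda$-axis, we obtain:

\begin{cor}
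For every $v\in\B_\R$ and almost every $w$, the couplings $\lambda$ for which
$\lambda(v+w)$ has a critical energy form a closed set of Hausdorff dimension at
most $1/2$. If $\alpha$ is a Liouville number, this set has dimension zero.
\end{cor}

We do not know whether the perturbation $w$ is needed in
Theorem~\ref{thm:main}, nor whether the bound is attained for any finite $\mu$.
In two situations no perturbation is needed.

\begin{theorem}\label{thm:every}
Let $\alpha$ be irrational.
\begin{enumerate}
\item For every $v\in\B_\R$, the set of critical energies has Hausdorff dimension
at most $1/\mu(\alpha)$. In particular, it has dimension zero for every Liouville
$\alpha$.
\item Given $\lambda_0>0$, for every sufficiently small $f\in\B_\R$ the set of
$(\lambda,E)$ such that $|\lambda|\leq\lambda_0$ and $E$ is critical for
$\lambda(2\cos2\pi x+f)$ has Hausdorff dimension at most $1/\mu(\alpha)$.
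\end{enumerate}
\end{theorem}

\medskip
Both theorems are deduced from an estimate inside one of Avila's hypersurfaces.
Let $v_0$ be critical with acceleration $j$, and let $y_0>0$ be small. Then
\[
h(v)=L(v,y_0)-2\pi jy_0
\]
is real-analytic near $v_0$, and it vanishes at all nearby critical potentials of
acceleration $j$ (see Section~\ref{s:prel}). Let $\mathcal A$ be the
$C^*$-algebra generated by the shift $(U\psi)(n)=\psi(n+1)$ and the operators of
multiplication by $f(x+n\alpha)$, $f\in C(\T)$. We regard \eqref{eq:op} as the
element $H_v=U+U^{-1}+v$ of $\mathcal A$. A \emph{null state} of $v$ is a state
$\omega$ on $\mathcal A$ with $\omega(H_v^2)=0$. It plays the role of the
expectation in a solution of $H_v\psi=0$.

\begin{theorem}\label{thm:key}
Let $v_t\in\B_\R$ be a real-analytic family defined for $t$ near $0\in\R^d$.
Suppose that $v_0$ is critical, that $h(v_t)\equiv0$, and that
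$\omega(\partial_{t_1}v_t|_{t=0})>0$ for every null state $\omega$ of $v_0$. Then
$0$ has a neighborhood $I$ such that
\[
\dimension\{t\in I:\ L(v_t,0)=0\}\leq d-1+\frac1{\mu(\alpha)} .
\]
\end{theorem}

The next result is used in the proof of Theorem~\ref{thm:key}, and it also
supplies directions to which that theorem applies. We write $X>0$ if
$X\in\mathcal A$ is positive and invertible.

\begin{theorem}\label{thm:states}
Let $v\in\B_\R$ be critical. Then:
\begin{enumerate}
\item the derivative $Dh(v)$ is not zero on $\B_\R$;
\item $\omega(U-U^{-1})=0$ for every null state $\omega$ of $v$;
\item there are a real trigonometric polynomial $w$ and a number $b\geq0$ such
that $Dh(v)w=0$ and $w+bH_v^2>0$.
\end{enumerate}
\end{theorem}

Part (1) is due to Avila, and part (3) is a version of his theorem on the
indefiniteness of the derivative \cite{Av}. We include proofs, since all three
parts follow from the same two lemmas.

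Section~\ref{s:prel} collects the tools that we need. We prove
Theorem~\ref{thm:states} in Section~\ref{s:states}, Theorem~\ref{thm:key} in
Section~\ref{s:key}, and Theorems~\ref{thm:main} and~\ref{thm:every} in
Section~\ref{s:main}. Several ideas are borrowed. The representation used in
Section~\ref{s:key}, and the cutting of the lattice near its singular sites, are
modeled on the chiral gauge of \cite{BJK}. Lower bounds by convexity in the
imaginary phase go back to Herman \cite{He} and Sorets--Spencer \cite{SS}.
Conjugation to a monotone family is in the spirit of Avila--Krikorian \cite{AK}.
Lemma~\ref{lem:boole} takes the place of the sum rule of Last--Wilkinson
\cite{LW} in the covering arguments of \cite{La,LS}.

\section{Preliminaries}\label{s:prel}

We write $e(x)=e^{2\pi ix}$ and $\|x\|_\T=\operatorname{dist}(x,\Z)$. The letters
$c,C$ denote positive constants, which may change from line to line.

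\medskip
\paragraph{\bf The Lyapunov exponent}
We use the following facts from \cite{Av}. The function $L(v,y)$ is jointly
continuous. It is convex and piecewise affine in $y$, with slopes in $2\pi\Z$,
and it is even in $y$ for real $v$. If $L(v,\cdot)$ is positive and affine near
$y$, then $A_v$ is uniformly hyperbolic on $\T+iy$. Uniform hyperbolicity is an
open condition, and the stable and unstable lines depend holomorphically on $x$
and $v$. It follows that a real $v$ is critical if and only if $L(v,0)=0$ and
$L(v,y)\geq2\pi|y|$ for all $y$. Hence the critical potentials form a closed set.

Let $v_0$ be critical, with $L(v_0,y)=2\pi jy$ for $0\leq y\leq y_1<\rho$. For
$0<\Im x<y_1$, the equation $H_{v_0,x}\psi=0$ has solutions $\psi_\pm$ which
decay at $\pm\infty$. Set
\[
m(x)=\frac{\psi_+(1)}{\psi_+(0)},\qquad
G(x)=\frac{\psi_+(0)\psi_-(0)}{\psi_+(0)\psi_-(-1)-\psi_+(-1)\psi_-(0)} .
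\]
The diagonal Green function $G$ is holomorphic, $m$ is meromorphic, and neither
vanishes identically. On each line $\T+iy$ free of zeros and poles of $m$, the
Lyapunov exponent equals $-\int\log|m|$.

Choose a strip $|\Im x-y_0|\leq3\delta$ inside $0<\Im x<y_1$ on which $m$ has no
zeros or poles. For $v$ in a small complex ball $\mathcal U\subset\B$ around
$v_0$, the functions $m=m_v$ and $G=G_v$ are defined and uniformly bounded on
this strip, they depend holomorphically on $v$, and $m_v$ has winding number $j$.
Write
\[
m_v(x)=e(jx)\,e^{-f_v(x)},\qquad\Phi(v)=\int_{\T+iy_0}f_v\,dx .
\]
Then $\Phi$ is holomorphic on $\mathcal U$, and with $h=\Re\Phi$,
\begin{equation}\label{eq:affine}
L(v,y)=2\pi jy+h(v)>0,\qquad v\in\mathcal U,\quad|y-y_0|\leq3\delta .
\end{equation}
By convexity, $h(v)\leq L(v,0)$. For the same reason, a real $v\in\mathcal U$ is
critical with acceleration $j$ if and only if $L(v,0)=h(v)=0$. Near any such $v$,
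the function $h$ coincides with the one constructed starting from $v$.

\medskip
\paragraph{\bf Determinants}
The algebra $\mathcal A$ is generated by $U$ and $V=e(x)$, and $UV=e(\alpha)VU$.
It carries the trace $\tau(\sum f_nU^n)=\int f_0\,dx$, and we denote the
associated von Neumann algebra by $\mathcal M$. For real $v$, the distribution of
$H_v$ under $\tau$ is the density of states $N_v$, and the Thouless formula reads
$\int\log|E|\,dN_v(E)=L(v,0)$.

In a von Neumann algebra with a faithful normal tracial state $\tau$, let $\rk X$
be the trace of the range projection of $X$. Let $\sv_u(X)$, $0<u<1$, be the
singular numbers, that is, the decreasing rearrangement of $|X|$. Put
\[
\ell(X)=\tau(\log|X|)=\int_0^1\log\sv_u(X)\,du .
\]
This is the logarithm of the Fuglede--Kadison determinant. We use the following
properties \cite{FK,Br,FaK}:
\begin{itemize}
\item $\ell(XX')=\ell(X)+\ell(X')$, $\ell(1+XX')=\ell(1+X'X)$, and
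$\ell(e^X)=\Re\tau(X)$;
\item $\ell(X(z))$ is subharmonic if $X(z)$ is holomorphic;
\item $\sv_u(X+X')\leq\sv_u(X)+\|X'\|$, and $\sv_u(X)=0$ for $u>\rk X$.
\end{itemize}

\begin{lemma}\label{lem:inverse}
Let $v\in\mathcal U$, $|y-y_0|\leq3\delta$ and
$\big|\log|\zeta|\big|<L(v,y)$. With all functions evaluated at $x+iy$, the
element $H=\zeta U+\zeta^{-1}U^{-1}+v$ satisfies $\ell(H)=L(v,y)$ and
\begin{equation}\label{eq:inverse}
H^{-1}=G\,(1-\zeta mU)^{-1}+\sum_{n\geq1}(\zeta^{-1}U^{-1}m)^n\,G .
\end{equation}
Moreover, $D\Phi(v)w=\int_{\T+iy}wG_v\,dx$.
\end{lemma}

\begin{proof}
By unique ergodicity, $mU$ and $U^{-1}m$ have spectral radius $e^{-L(v,y)}$, so
the series converge. For $\zeta=1$, \eqref{eq:inverse} is the usual expression
for the Green function in terms of $\psi_\pm$. It is an identity between Laurent
series in $U$, so it persists when $U$ is replaced by $\zeta U$. The relation
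$m(x)+m(x-\alpha)^{-1}+v(x)=0$ gives
\[
H=-(1-\zeta mU)\;m(\cdot-\alpha)^{-1}\,(1-\zeta^{-1}U^{-1}m).
\]
The logarithms of the two outer factors are series in non-zero powers of $U$, so
they have trace zero. Hence $\ell(H)=-\int\log|m|=L(v,y)$. Differentiating the
factorization at $\zeta=1$ in the direction $w$, we get in the same way
$\tau(H^{-1}w)=-\int m^{-1}(Dm)w\,dx=D\Phi(v)w$.
\end{proof}

\medskip
\paragraph{\bf Continued fractions}
Recall that $\mu=1+\limsup\log q_{n+1}/\log q_n$, that
$\|q_n\alpha\|_\T\leq1/q_{n+1}$, and that $\|k\alpha\|_\T\geq1/(2q_n)$ for
$0<|k|<q_n$. The next lemma selects the scales at which we work. We write
$\Lambda=\log(1/\eps)$, and $\eps^{o(1)}$ stands for $e^{o(\Lambda)}$.

\begin{lemma}\label{lem:scales}
Given $\delta>0$, there is a sequence of triples $(q,\eps,M)$, where $q$ is one
of the $q_n$, $M$ is an integer and $\eps\to0$, along which
\begin{enumerate}
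\item $M/\Lambda\to\infty$ and $M=\eps^{o(1)}$;
\item $\min_{0<|k|\leq2M}\|k\alpha\|_\T=\eps^{o(1)}$ and
$\sum_{0<|k|\leq M}e^{-\delta|k|}/\|k\alpha\|_\T=o(\Lambda)$;
\item $M^2\|q\alpha\|_\T\leq\eps$ and $q=\eps^{-1/(\mu-1)+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\beta(\alpha)=0$, so that $\log\|k\alpha\|_\T=o(|k|)$ and the sum
in (2) is bounded. Take $q=q_n$ along a subsequence on which
$\log q_{n+1}/\log q_n\to\mu-1$. Let $M/\log q_{n+1}$ tend to infinity so slowly
that $M\leq\log^2q_{n+1}$ and
$\max_{0<k\leq2M}\big|\log\|k\alpha\|_\T\big|=o(\log q_{n+1})$. Put
$\eps=M^2/q_{n+1}$.

If $\beta(\alpha)>0$, then $\mu=\infty$. Take $q=q_n$ with $q_{n+1}\geq e^{cq}$.
The sum $s_q=\sum_{0<|k|<q}e^{-\delta|k|}/\|k\alpha\|_\T$ is $o(q)$ by dominated
convergence. Put $\Lambda=\sqrt{q(s_q+\log q)}$ and $M=[q/3]$.
\end{proof}

\medskip
\paragraph{\bf Hausdorff dimension}
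We need three standard facts \cite{Ma}.
\begin{itemize}
\item If the $r$-neighborhood of $X\subset\R^d$ has measure $\mathfrak m$, then
$X$ can be covered by $C\mathfrak m r^{-d}$ balls of radius $2r$.
\item A compact set of dimension greater than $s$ carries a probability measure
which gives mass at most $Cr^s$ to each ball of radius $r$ (Frostman's lemma).
\item If $X\subset\R^n\times\R^p$ has dimension at most $s$, then for almost
every $\xi\in\R^p$ the slice of $X$ over $\xi$ has dimension at most $s-p$. It is
empty if $s<p$.
\end{itemize}

\section{Proof of Theorem \ref{thm:states}}\label{s:states}

Let $v$ be critical and $A=A_v$. An \emph{invariant form} is a measurable
function $X$ on $\T$, with values in the symmetric $2\times2$ matrices, such that
$X(x+\alpha)=A(x)X(x)A(x)^T$ almost everywhere. This implies
\begin{equation}\label{eq:entries}
X_{22}=X_{11}(\cdot-\alpha),\qquad
2vX_{12}=X_{11}(\cdot+\alpha)-X_{11}(\cdot-\alpha)-v^2X_{11}.
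\end{equation}
Since $v\not\equiv0$, an invariant form is determined by $X_{11}$. Let
$\langle X,X'\rangle$ be the polarization of the determinant. On real symmetric
matrices it has signature $(+,-,-)$, and on a pair of invariant forms it is
constant by ergodicity.

For $0<\Im x<y_1$, put $\Psi_\pm=(\psi_\pm(0),\psi_\pm(-1))^T$ and
\[
Q=\frac{\Psi_+\Psi_-^T+\Psi_-\Psi_+^T}{2\det(\Psi_+,\Psi_-)} .
\]
This function is holomorphic and satisfies the invariance relation. Also,
$Q_{11}=G$ and $\det Q=-1/4$. For a finite real measure $\nu$ on $\T$, let
$F_\nu(x)=\widehat\nu(0)+2\sum_{k>0}\widehat\nu(k)e(kx)$ be its Herglotz
integral, and let $\nu'$ be the density of its absolutely continuous part.

\begin{lemma}\label{lem:boundary}
Suppose that $Dh(v)w=\int w\,d\nu$ for all real trigonometric polynomials $w$.
Then $G-F_\nu$ extends holomorphically to $|\Im x|<y_1$. The function $Q$ has
boundary values almost everywhere on $\T$, and $\Re Q$ is an invariant form with
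$\Re Q_{11}=\nu'$. If $\det\Re Q\geq0$, then $\Re Q=0$ and $\Im Q$ is definite,
with constant sign.
\end{lemma}

\begin{proof}
Write $G=\sum g_ke(kx)$. By Lemma~\ref{lem:inverse},
$2\widehat\nu(k)=g_k+\overline{g_{-k}}$. Therefore
\[
G-F_\nu=i\Im g_0+\sum_{k>0}\big(g_{-k}\,e(-kx)-\overline{g_{-k}}\,e(kx)\big).
\]
This series converges for $|\Im x|<y_1$ and is purely imaginary on $\T$. By
Fatou's theorem, $G$ has vertical limits almost everywhere, with real part
$\nu'$. By \eqref{eq:entries}, $Q$ has vertical limits as well.

The equation $\det Q=-1/4$ says that $\det\Im Q=\det\Re Q+1/4$ and
$\langle\Re Q,\Im Q\rangle=0$. If $\det\Re Q\geq0$, then $\Im Q$ is definite, and
its sign is constant by ergodicity. A non-zero form orthogonal to a definite one
has negative determinant, so $\Re Q=0$.
\end{proof}

\begin{lemma}\label{lem:form}
Let $\omega$ be a null state of $v$, and let $\nu_\omega$ be the probability
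measure obtained by restricting $\omega$ to $C(\T)$. There is a real, integrable,
positive semidefinite invariant form $R$ with $R_{11}=\nu_\omega'$ and
$\det R\geq(\Im\omega(U))^2$.
\end{lemma}

\begin{proof}
Let $\xi$ be the cyclic vector of the GNS representation of $\omega$, so that
$H_v\xi=0$. The pair $\Xi=(\xi,U^{-1}\xi)^T$ satisfies $U\Xi=A\Xi$. Define a
positive semidefinite Hermitian matrix measure by
$\int f\,d\nu_{ab}=\langle\Xi_a,f\Xi_b\rangle$. Since $U^{-1}fU=f(\cdot-\alpha)$,
the image of $\nu$ under $x\mapsto x-\alpha$ is $A\nu A^T$. As $\det A=1$, the
measure $\Im\nu_{12}$ is invariant under the rotation. Hence it is
$\pm\Im\omega(U)$ times Lebesgue measure. Take for $R$ the real part of the
density of the absolutely continuous part of $\nu$.
\end{proof}

\noindent Proof of (1). Suppose that $Dh(v)=0$, and apply
Lemma~\ref{lem:boundary} with $\nu=0$. Then $G$ extends across $\T$, and by
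\eqref{eq:entries} $Q$ extends meromorphically. Its poles form a discrete set
invariant under $x\mapsto x+\alpha$, so there are none. On $\T$ we have
$\Re Q_{11}=0$, so $\Re Q=0$ and $\Im Q$ is definite. For small $\Im x>0$ it
follows that $\Psi^TQ^{-1}\Psi\neq0$ for all real $\Psi\neq0$, whereas
$\Psi_+^TQ^{-1}\Psi_+=0$. Thus $m$ takes no values in $\R\cup\{\infty\}$ there,
and its winding number is zero. This contradicts $j\geq1$.

\medskip
\noindent Proof of (2). Suppose that $\Im\omega(U)\neq0$. By
Lemma~\ref{lem:form}, there exists an integrable positive invariant form with
determinant one. Let $R$ be any such form. Then
$R(x+\alpha)^{-1/2}A(x)R(x)^{1/2}$ is a rotation. Since
$A_{v+w}=A\,(1+we_2e_1^T)$,
\[
\|R(x+\alpha)^{-1/2}A_{v+w}(x)R(x)^{1/2}\|\leq1+|w(x)|R_{11}(x).
\]
Hence $h(v+w)\leq L(v+w,0)\leq\int|w|R_{11}$ for small $w$. As $h(v)=0$, we get
$|Dh(v)w|\leq\int|w|R_{11}$. So $Dh(v)$ is an absolutely continuous measure
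$\nu$, and
\begin{equation}\label{eq:domination}
|\nu'|\leq R_{11}\quad\text{almost everywhere, for every such }R.
\end{equation}

By (1), $\nu'\not\equiv0$, so Lemma~\ref{lem:boundary} shows that $\det\Re Q<0$.
Fix one $R$. Let $X_1$ be the normalized component of $\Re Q$ orthogonal to $R$,
and let $X_2$ complete $R,X_1$ to a positively oriented orthonormal frame. The
forms $X_1,X_2$ are invariant, and they are integrable because $-R\leq X_i\leq R$.
The combinations $a_0R+a_1X_1+a_2X_2$ with constant coefficients such that
$a_0>0$ and $a_0^2-a_1^2-a_2^2=1$ are all admissible in \eqref{eq:domination}. At
almost every $x$, their values exhaust the positive matrices of determinant one.
Using a countable dense set of coefficients we obtain $\nu'=0$, a contradiction.

\medskip
\noindent Proof of (3). Suppose that the convex cone of all $w+bH_v^2$ with
$Dh(v)w=0$ and $b\geq0$ does not meet the open cone $\{X>0\}$. By the
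Hahn--Banach theorem, some state $\omega$ is non-positive on the first cone. Then
$\omega$ is a null state, and it vanishes on the kernel of $Dh(v)$. Hence
$\omega(w)=\kappa\,Dh(v)w$ for all real trigonometric polynomials $w$, and
$\kappa\neq0$ because $\omega(1)=1$.

Lemma~\ref{lem:boundary} applies with $\nu=\nu_\omega/\kappa$. The invariant
forms $\kappa\Re Q$ and $R$, with $R$ from Lemma~\ref{lem:form}, have the same
upper left entry, so they coincide. Thus $\det\Re Q\geq0$. It follows that
$\nu_\omega$ is singular and that $\Im G$ has constant sign on $\T$. Therefore
$\Im F_{\nu_\omega}$ is bounded on one side on $\T$. On the other hand,
$(F_{\nu_\omega}-1)/(F_{\nu_\omega}+1)$ is an inner function of $e(x)$ which
vanishes at the origin, so its boundary values are uniformly distributed on the
circle. This means that $\Im F_{\nu_\omega}$ has the Cauchy distribution, which
is unbounded on both sides. \qed

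\section{Proof of Theorem \ref{thm:key}}\label{s:key}

\subsection{Outline of the proof}
Let $j$ be the acceleration of $v_0$ and put $Y=V^jU$. In \cite{BJK}, the
critical almost Mathieu operator is written in a basis in which $Y$ is diagonal,
and it becomes a Jacobi matrix whose hopping vanishes at one phase. No such
formula exists for a general potential. However, the singularity is still visible
at complex phases. After the change of gauge $U\mapsto e^{\Phi(v)}U$, the first
term of \eqref{eq:inverse} behaves like $(1-Y)^{-1}$.

The shift to complex phases can be performed without changing $Y$. Consequently,
the determinant of the resolvent, compressed to the spectral subspace on which
$|Y-1|\asymp\eps$, can be computed at complex phases. Convexity carries the
result back to the real axis. Where the Lyapunov exponent vanishes, we find that
the compressed resolvent has size $1/\eps$.

For $\eps\approx1/q_{n+1}$, the sites which span this subspace come in long
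progressions with step $q_n$. Therefore the large resolvent is already seen in a
finite block of length about $q_n$. By monotonicity in $t_1$, this confines $t$
to about $q_n$ layers of total thickness about $1/q_{n+1}$. Such a covering gives
the exponent $1/\mu$.

The argument requires a H\"older bound for the density of states at energy zero.
We begin by showing that the parameters at which this bound fails also form a
small set.

\subsection{A monotone family}
Extend $v_t$ to complex $t$ and set
\[
K(t)=e^{\Phi(v_t)}U+e^{-\Phi(v_t)}U^{-1}+v_t .
\]
For real $t$, the number $\Phi(v_t)$ is purely imaginary. So $K(t)$ is the image
of $H_{v_t}$ under a trace-preserving automorphism. It is self-adjoint and has
distribution $N_t=N_{v_t}$. We write $\partial_1=\partial/\partial t_1$ and
$\Im X=(X-X^*)/2i$.

\begin{lemma}\label{lem:monotone}
There are a Laurent polynomial $B$ in $U,V$ and constants $c,r_0>0$ with the
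following property. Put $S=1+t_1B$, $S^\sharp=1+t_1B^*$ and $\wK=S^\sharp KS$. If
$\max|t_i|\leq5r_0$ and $t_2,\dots,t_d$ are real, then $\|t_1B\|\leq1/2$ and
\[
\partial_1\wK\geq c\quad\text{for real }t_1,\qquad
\Im\wK\geq c\Im t_1\quad\text{for }\Im t_1\geq0 .
\]
\end{lemma}

\begin{proof}
Let $w=\partial_1v_t|_{t=0}$. The automorphism which takes $H_{v_0}$ to $K(0)$
takes $w+(D\Phi(v_0)w)(U-U^{-1})$ to $\partial_1K(0)$. By
Theorem~\ref{thm:states}(2) and the hypothesis, every state which vanishes on
$K(0)^2$ is positive on $\partial_1K(0)$. The state space is weak-$*$ compact, so
$\partial_1K(0)+2bK(0)^2>0$ for large $b$. If $B$ is close to $bK(0)$, then
\[
\partial_1\wK(0)=\partial_1K(0)+B^*K(0)+K(0)B>0 .
\]
The claims follow by continuity and Taylor's formula.
\end{proof}

From now on $I=[-r_0,r_0]^d$.

\begin{lemma}\label{lem:wegner}
For $0<s<1$, the set of $t\in I$ with $\sup_{r>0}r^{-s}N_t((-r,r))=\infty$ has
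Hausdorff dimension at most $d-1+s$.
\end{lemma}

\begin{proof}
For self-adjoint $X$, let $n(X)$ be the trace of its spectral projection on
$(0,\infty)$. This quantity is monotone in $X$ and invariant under
$X\mapsto S^*XS$. By Lemma~\ref{lem:monotone}, for small $r$,
\begin{align*}
N_t((-r,r))&\leq n(\wK(t)+rS^*S)-n(\wK(t)-rS^*S)\\
&\leq n(\wK(t+Cre_1))-n(\wK(t-Cre_1)).
\end{align*}
Integrating in $t_1$ first, we get $\int_{2I}N_t((-r,r))\,dt\leq Cr$.

Let $X_r=\{t\in I:N_t((-r,r))\geq r^s\}$. If $t'$ is within $r$ of $X_r$, then
$N_{t'}((-Cr,Cr))\geq r^s$. So the $r$-neighborhood of $X_r$ has measure at most
$Cr^{1-s}$, and $X_r$ is covered by $Cr^{-(d-1+s)}$ balls of radius $2r$. Every
point of the set in the lemma belongs to $X_r$ for infinitely many dyadic $r$,
and the claim follows.
\end{proof}

Fix $s$ with $1/\mu<s<1$. In view of Lemma~\ref{lem:wegner}, it suffices to prove
that for each $C_*$ the compact set
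\[
\mathcal Z=\{t\in I:\ L(v_t,0)=0,\ \ N_t((-r,r))\leq C_*r^s
\text{ for all }r>0\}
\]
has dimension at most $d-1+s$.

\subsection{A large determinant}
Let $(q,\eps,M)$ run through the sequence of Lemma~\ref{lem:scales}, with
$\delta$ as in \eqref{eq:affine}. All estimates below hold for small $\eps$,
uniformly in $t$. Put
\[
C_0=\max(3,1/s),\qquad\eta=\eps^{C_0},\qquad g=\eta^2 .
\]
Since $M/\Lambda\to\infty$, the quantity $e^{-cM}$ is smaller than any power of
$\eps$.

For $t\in I$, let $t^*=t+i\eta e_1$ and $v=v_{t^*}$. Define
\[
K_*=e^{\Phi(v)-g}U+e^{g-\Phi(v)}U^{-1}+v,\qquad
\wK_*=S^\sharp(t^*)K_*S(t^*).
\]
Since $\wK_*=\wK(t^*)+O(\eta^2)$, Lemma~\ref{lem:monotone} gives
\begin{equation}\label{eq:dissipative}
\Im\wK_*\geq c\eta,\qquad\|\wK_*^{-1}\|+\|K_*^{-1}\|\leq C/\eta .
\end{equation}
Let $P\in\mathcal M$ be the spectral projection of $Y=V^jU$ on the arc
$\{e(\theta):\eps\leq\theta\leq2\eps\}$. Then $\tau(P)=\eps$.

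\begin{lemma}\label{lem:det}
For every $t\in\mathcal Z$ there are integers $a,b=o(\Lambda)$ such that
$\Gamma=PV^{-a}K_*^{-1}V^{-b}P$ satisfies
$\ell(1+\Gamma)\geq(1-o(1))\,\eps\Lambda$.
\end{lemma}

\begin{proof}
For real $z$, the substitution
\[
\sigma_z:\quad V\mapsto e(z)V,\qquad U\mapsto e(-jz)U
\]
defines a trace-preserving automorphism of $\mathcal M$ which fixes $Y$ and $P$.
Applied to $K_*$ or to $V^{-b}PV^{-a}$, it extends holomorphically to
$|\Im z|<\rho$. Let $y\in\{y_0,y_0+\delta\}$. Then $\sigma_{iy}(K_*)$ has the form
considered in Lemma~\ref{lem:inverse}, with $\zeta=e^{\Phi(v)-g+2\pi jy}$ and
$\log|\zeta|=L(v,y)-g$. The second term in \eqref{eq:inverse} is uniformly
bounded. In the first term, $\zeta mU=e^{-g}e^{\Phi-f}Y$, where $f=f_v$ and
$\Phi=\Phi(v)$. Thus
\begin{gather}
\ell(\sigma_{iy}(K_*))=2\pi jy+h(v),\label{eq:ellK}\\
\sigma_{iy}(K_*)^{-1}=G\,(1-e^{-g}e^{\Phi-f}Y)^{-1}+O(1).\notag
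\end{gather}
Here and below, functions in operator identities are evaluated at $x+iy$.

\smallskip
\noindent\emph{Step 1: removing $f$.} Let
\[
\chi(x)=\sum_{0<|k|\leq M}\frac{\widehat f(k)}{e(k\alpha)-1}\,e(kx).
\]
On the strip $|\Im x-y_0|\leq2\delta$ we have
$|\widehat f(k)e(kx)|\leq Ce^{-2\pi\delta|k|}$. On this strip, therefore,
\[
f-\Phi=\chi(\cdot+\alpha)-\chi+O(e^{-cM}),
\]
and $\chi=o(\Lambda)$ by Lemma~\ref{lem:scales}(2). Since
$e^{\chi-\chi(\cdot+\alpha)}Y=e^\chi Ye^{-\chi}$, we obtain
\[
\sigma_{iy}(K_*)^{-1}=F_1\,\varphi(Y)\,F_2+O(1),
\]
where $F_1=Ge^{\chi}$, $F_2=e^{-\chi}$ and $\varphi(Y)=(1-e^{-g}Y)^{-1}$.

\smallskip
\noindent\emph{Step 2: the choice of $a$ and $b$.} Each $F_i$ is bounded by
$\eps^{o(1)}$ on the strip of Step 1. Its maximal modulus on $\T+iy_0$ is at
least $\eps^{o(1)}$, because $G_{v_0}\not\equiv0$. Its Fourier coefficients $c_k$
on this line satisfy $|c_k|\leq\eps^{o(1)}e^{-4\pi\delta|k|}$. From
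\[
\sum|c_k|\leq\max|c_k|^{1/2}\sum|c_k|^{1/2}
\]
we see that the largest coefficient has modulus $\eps^{o(1)}$, and hence that its
index is $o(\Lambda)$. Let $a$ and $b$ be these indices for $F_1$ and $F_2$. The
functions $\widetilde F_1=e(-ax)F_1$ and $\widetilde F_2=e(-bx)F_2$ are still
bounded by $\eps^{o(1)}$ on the strip. Their mean values $\kappa_1,\kappa_2$ have
modulus $\eps^{o(1)}$.

\smallskip
\noindent\emph{Step 3: the determinant at height $y$.} Put
\[
\Gamma_y=P\,\sigma_{iy}(V^{-a})\,\sigma_{iy}(K_*)^{-1}\sigma_{iy}(V^{-b})\,P
=P\widetilde F_1\varphi(Y)\widetilde F_2P+O(\eps^{o(1)}).
\]
Expand $\widetilde F_1$ and $\widetilde F_2$ in powers $V^k$ and $V^l$. The
coefficients on $\T+iy$ decay exponentially and $\|\varphi(Y)\|\leq C/g$, so the
terms with $\max(|k|,|l|)>M$ contribute $o(1)$. For the other terms,
$YV=e(\alpha)VY$ gives
\[
PV^k\varphi(Y)V^lP=PV^{k+l}P\,\varphi(e(l\alpha)Y).
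\]
By Lemma~\ref{lem:scales}(2), $PV^nP=0$ for $0<|n|\leq2M$, and
$\|P\varphi(e(l\alpha)Y)\|\leq\eps^{o(1)}$ for $0<|l|\leq M$. Hence
\[
\Gamma_y=\kappa_1\kappa_2\,P\varphi(Y)+O(\eps^{o(1)}).
\]
On the range of $P$ we have $|\varphi(Y)|\asymp1/\eps$, so all singular numbers
of $1+\Gamma_y$ on this range are $\eps^{-1+o(1)}$. Therefore
\begin{equation}\label{eq:ellGamma}
\ell(1+\Gamma_y)=(1+o(1))\,\eps\Lambda .
\end{equation}

\smallskip
\noindent\emph{Step 4: return to the real axis.} The function
$\ell(\sigma_z(K_*+V^{-b}PV^{-a}))$ is subharmonic and does not depend on
$\Re z$. So it is a convex function $\phi(y)$ of $y=\Im z$. For
$y\in\{y_0,y_0+\delta\}$, \eqref{eq:ellK} and \eqref{eq:ellGamma} give
\[
\phi(y)=\ell(\sigma_{iy}(K_*))+\ell(1+\Gamma_y)
=2\pi jy+h(v)+(1+o(1))\,\eps\Lambda .
\]
Since $h(v)=O(\eta)$, convexity yields
\[
\ell(K_*)+\ell(1+\Gamma)=\phi(0)\geq(1-o(1))\,\eps\Lambda .
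\]
Finally, $K_*=K(t)+O(\eta)$ and $t\in\mathcal Z$. By the Thouless formula,
\begin{align*}
\ell(K_*)&\leq\int\log(|E|+C\eta)\,dN_t(E)\\
&=\int\log\Big(1+\frac{C\eta}{|E|}\Big)dN_t(E)\leq C\eta^s\leq C\eps .
\qedhere
\end{align*}
\end{proof}

\subsection{Cutting into blocks}
The elements $V$ and $Y$ also generate $\mathcal M$. We can thus represent
$\mathcal M$ by covariant families of operators on $\ell^2(\Z)$, indexed by
$\theta\in\T$, with
\[
V\delta_n=\delta_{n+1},\qquad Y\delta_n=e(\theta+n\alpha)\delta_n .
\]
The trace is the average over $\theta$ of the $(0,0)$ entry. In this
representation $S$ and $S^\sharp$ have bounded bandwidth, and the entries of
$\wK_*$ are bounded by $Ce^{-c|n-n'|}$.

Call a site $n$ \emph{marked} if $\theta+n\alpha\in[\eps,2\eps]$ modulo one. Then
$P$ is the projection on the marked sites. Let $\Pi$ be the projection on the
sites within distance $M$ of a marked site.

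Partition $\Z$ into consecutive blocks of length $\widetilde q=M^2q$, with an
offset which is uniformly distributed and independent of $\theta$. Covariant
families which depend on both $\theta$ and the offset form a larger von Neumann
algebra, to which $\tau$ extends. For a block $J$, let $T_J$ and $\Pi_J$ be the
compressions of $\wK_*$ and $\Pi$ to $J$. Note that $\Pi_J$ does not depend on
$t$. By \eqref{eq:dissipative}, $\|T_J^{-1}\|\leq C/\eta$.

Since $s>1/\mu$, we can fix $\kappa>0$ with
\begin{equation}\label{eq:kappa}
\kappa<s-\frac{1-s}{\mu-1}.
\end{equation}
We say that $J$ is \emph{resonant} for $t$ if
$\|\Pi_JT_J^{-1}\Pi_J\|>\eps^{\kappa-1}$. Let $p(t)$ be the probability that the
site $0$ is marked and lies within distance $M$ of a resonant block.

\begin{lemma}\label{lem:blocks}
For every $t\in\mathcal Z$ we have $p(t)\geq\kappa\eps/(2C_0)$.
\end{lemma}

\begin{proof}
Put $X_1=PV^{-a}S(t^*)$ and $X_2=S^\sharp(t^*)V^{-b}P$. These operators are
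uniformly bounded and have bandwidth at most $M$, so
$\Gamma=X_1\Pi\wK_*^{-1}\Pi X_2$.

Let $T=\bigoplus_JT_J$. Write $\wK_*-T=W_1+W_2$, where $W_1$ consists of the
entries with $|n-n'|\leq M$. Then $\|W_2\|\leq Ce^{-cM}$, and the resolvent
identity gives
\[
\wK_*^{-1}\Pi=T^{-1}\Pi-\wK_*^{-1}W_1T^{-1}\Pi+o(1).
\]
Let $\Pi'$ be the projection on the sites which lie within distance $M$ of an end
of their block $J$, and for which $\Pi_J\neq0$. Then
$W_1T^{-1}\Pi=W_1\Pi'T^{-1}\Pi$.

If $\Pi'\delta_0\neq0$, there is a marked site $n$ with $|n|\leq2\widetilde q$.
Group these $n$ by their residue modulo $q$. Since $M^2\|q\alpha\|_\T\leq\eps$,
each residue confines $\theta$ to an interval of length $C\eps$. The position of
$0$ in its block is independent of $\theta$, so
\[
\rk(W_1T^{-1}\Pi)\leq\tau(\Pi')\leq\frac{CM}{\widetilde q}\cdot q\eps=o(\eps).
\]

Now split $\Pi T^{-1}\Pi$ into its resonant and non-resonant blocks. The
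non-resonant part has norm at most $\eps^{\kappa-1}$. The resonant part,
multiplied on the right by $X_2$, annihilates all sites except the marked ones
within distance $M$ of a resonant block. So this product has rank at most $p(t)$.
We conclude that
\[
\sv_u(\Gamma)\leq C\eps^{\kappa-1}\qquad\text{for }u>p(t)+o(\eps).
\]
Also $\|\Gamma\|\leq C\eps^{-C_0}$ and $\Gamma=P\Gamma P$. Therefore
\[
\ell(1+\Gamma)\leq\int_0^\eps\log(1+\sv_u(\Gamma))\,du
\leq(1-\kappa+o(1))\,\eps\Lambda+C_0\,p(t)\Lambda .
\]
Comparing with Lemma~\ref{lem:det}, we obtain the claim.
\end{proof}

\subsection{The size of a resonant set}
Put $r=\eps/\widetilde q$. By Lemma~\ref{lem:scales}, $q\leq\eps^{-1+o(1)}$, so
$r\geq\eta$.

\begin{lemma}\label{lem:boole}
Fix $\theta$ and a block $J$. The $r$-neighborhood of the set of $t\in I$ for
which $J$ is resonant has measure at most $\eps^{1-\kappa+o(1)}$, uniformly in
$\theta$ and $J$.
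\end{lemma}

\begin{proof}
Let $\mathcal T(t')$ be the compression of $\wK(t')$ to $J$. It is Hermitian for
real $t'$. If $|t'-t|\leq r$, then the matrix $T_J$ at the point $t$ satisfies
$\|T_J-\mathcal T(t')\|\leq C_1r$. Put
\[
Z=\eps^{1-\kappa}\Pi_J+C_1r .
\]
Any $q$ consecutive sites contain at most $1+2q\eps$ marked ones. Hence $\Pi_J$
has rank at most $CM^3(1+q\eps)\leq\eps^{o(1)}$, and
\begin{equation}\label{eq:trZ}
\Tr Z\leq\eps^{1-\kappa+o(1)} .
\end{equation}

Suppose that $Z^{-1/2}\mathcal T(t')Z^{-1/2}$ has no eigenvalue in $[-2,2]$. This
matrix differs from $Z^{-1/2}T_JZ^{-1/2}$ by at most one in norm. So
$\|Z^{1/2}T_J^{-1}Z^{1/2}\|\leq1$, and $J$ is not resonant for $t$. The
neighborhood in question is thus contained in the closed set $X$ of those
$t'\in2I$ for which there is an eigenvalue in $[-2,2]$.

Fix $t'_2,\dots,t'_d$ and let $z=t'_1$ vary in the half-disc $|z|<4r_0$,
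$\Im z>0$. There $\Im\mathcal T(z)\geq c\Im z$, so the eigenvalues $\zeta_i(z)$
of $Z^{-1/2}\mathcal T(z)Z^{-1/2}$ lie in the upper half-plane. Consider the
positive harmonic function
\[
\Theta(z)=-\Im\int_{-3}^3\Tr\big(Z(\mathcal T(z)+uZ)^{-1}\big)\,du
=\sum_i\int_{-3}^3\frac{\Im\zeta_i(z)}{|\zeta_i(z)+u|^2}\,du .
\]
The first expression shows that $\Theta(ir_0)\leq C\Tr Z$. The second shows that
$\liminf\Theta\geq\pi$ at every point of the slice of $X$. So this slice has
harmonic measure at most $C\Tr Z$, seen from $ir_0$. On $[-2r_0,2r_0]$ harmonic
measure is comparable to length. Integrating over $t'_2,\dots,t'_d$ and using
\eqref{eq:trZ} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
Suppose that $\dimension\mathcal Z>d-1+s$. Let $\nu$ be a probability measure on
$\mathcal Z$ which gives mass at most $Cr^{d-1+s}$ to balls of radius $r$, for
all $r$. At most two blocks come within distance $M$ of the site $0$, and this
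site is marked with probability $\eps$. By Lemma~\ref{lem:blocks} and Fubini's
theorem,
\[
\frac{\kappa\eps}{2C_0}\leq\int p(t)\,d\nu(t)
\leq2\eps\,\sup_{\theta,J}\ \nu\{t:\ J\text{ is resonant for }t\}.
\]
By Lemma~\ref{lem:boole}, each set on the right is covered by
$\eps^{1-\kappa+o(1)}r^{-d}$ balls of radius $2r$, where $r=\eps/\widetilde q$.
By Lemma~\ref{lem:scales}, its $\nu$-measure is therefore at most
\[
\eps^{1-\kappa+o(1)}r^{s-1}=\eps^{s-\kappa+o(1)}q^{1-s}
=\eps^{\,s-\kappa-\frac{1-s}{\mu-1}+o(1)} .
\]
This tends to zero by \eqref{eq:kappa}, a contradiction. Hence
$\dimension\mathcal Z\leq d-1+s$. Since $s>1/\mu$ was arbitrary and $I$ does not
depend on $s$, the theorem follows. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:every}}\label{s:main}

Let $\mathcal P_n$ be the space of real trigonometric polynomials of degree at
most $n$. We first divide the critical locus into pieces, on each of which a
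single $\mathcal P_n$ provides the direction required in Theorem~\ref{thm:key}.

\begin{lemma}\label{lem:pieces}
The set of critical potentials in $\B_\R$ is a countable union of closed sets $X$
with the following property. There is $n=n(X)$ such that
\[
\dimension\Psi^{-1}(X)\leq D-2+1/\mu
\]
for every real-analytic map $\Psi$ from an open subset of $\R^D$ to $\B_\R$ whose
derivative, at every point, has range containing $\mathcal P_n$.
\end{lemma}

\begin{proof}
Let $v_0$ be critical with acceleration $j$. By Theorem~\ref{thm:states}, there
are $n$, $b\geq0$ and $w_1,w_2\in\mathcal P_n$ such that
\[
Dh(v_0)w_1=0,\qquad w_1+bH_{v_0}^2>0,\qquad Dh(v_0)w_2\neq0 .
\]
For real $v$ in a small closed ball around $v_0$, the polynomial
\[
w_v=w_1-\frac{Dh(v)w_1}{Dh(v)w_2}\,w_2
\]
satisfies $Dh(v)w_v=0$ and $w_v+bH_v^2>0$. In particular, $\omega(w_v)>0$ for all
null states of $v$. Let $X$ be the set of $v$ in this ball with
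$L(v,0)=h(v)=0$. It is closed, and it consists of the critical potentials of
acceleration $j$ in the ball. Since $\B_\R$ is separable, countably many such
sets cover the critical locus.

Let $\Psi(z)=v\in X$. The gradient of $h\circ\Psi$ at $z$ is not zero, because
$Dh(v)w_2\neq0$. Near $z$, the equation $h\circ\Psi=0$ therefore defines an
analytic hypersurface, which contains $\Psi^{-1}(X)$. Any vector which $D\Psi(z)$
maps to $w_v$ is tangent to this hypersurface. Parametrize the hypersurface by
$t\in\R^{D-1}$, with this vector as $\partial/\partial t_1$ at $z$.
Theorem~\ref{thm:key} with $d=D-1$ gives the required bound near $z$, and
countably many such neighborhoods cover $\Psi^{-1}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first statement follows from the second with $k=1$, $v_\lambda=\lambda v$ and
$a_\lambda=\lambda$, since there are no critical energies at $\lambda=0$.

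To prove the second, fix one of the sets $X$ of Lemma~\ref{lem:pieces} and let
$n=n(X)$. Write $w=w_\xi+w'$, where $w_\xi$ contains the first $n$ harmonics and
$\xi\in\R^{2n}$ is the vector of their coefficients. For fixed $w'$, the lemma
applies to
\[
\Psi(\lambda,E,\xi)=v_\lambda+a_\lambda(w_\xi+w')-E,\qquad D=k+1+2n .
\]
Thus $\dimension\Psi^{-1}(X)\leq2n+k-1+1/\mu$. For almost every $\xi$, the slice
of $\Psi^{-1}(X)$ over $\xi$ has dimension at most $k-1+1/\mu$, and it is empty
if $k=0$.

The set of $w$ for which this conclusion fails is Borel. Indeed, $X$ is closed,
so the Hausdorff content of the part of the slice in a given compact set is upper
semicontinuous in $w$. By Fubini's theorem, the conclusion holds for almost every
$w$. It remains to take the union over the countably many sets $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
(1) Let $E_0$ be a critical energy of acceleration $j$, and put $v_t=v-E_0+t$.
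The critical energies of acceleration $j$ near $E_0$ correspond to zeros of the
analytic function $h(v_t)$. If this function does not vanish identically, $E_0$
is isolated among them. If it does, Theorem~\ref{thm:key} applies with $d=1$,
because $\partial_tv_t=1$. Countably many neighborhoods cover the critical
energies of each acceleration, and the claim follows.

(2) For the almost Mathieu operator one has \cite{Av}
\[
L(2\lambda\cos2\pi x-E,\,y)
=\max\big\{L(2\lambda\cos2\pi x-E,\,0),\ \log|\lambda|+2\pi|y|\big\}.
\]
Its critical points form the compact set $\{\pm1\}\times\Sigma_\alpha$. At each
of them $j=1$, and $h=\log|\lambda|$ along the almost Mathieu family. In
particular $Dh\cdot1=0$ and $Dh\cdot\cos2\pi x\neq0$ there.

Let $u=2\cos2\pi x+f$. The critical potentials form a closed set. So if $f$ is
small, every critical potential $\lambda u-E$ with $|\lambda|\leq\lambda_0$ is
close to one of the almost Mathieu critical points. By \eqref{eq:affine} and
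convexity, it has acceleration one and lies on $\{h=0\}$. By compactness and
continuity, $Dh\cdot u\neq0$ at this potential, and the function
\[
w=1-\frac{Dh\cdot1}{Dh\cdot u}\,u
\]
is positive. Thus $\{h=0\}$ is locally an analytic curve in the
$(\lambda,E)$-plane, along which the potential moves in the direction $w$.
Theorem~\ref{thm:key} applies to this curve with $d=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} A.~Avila, \textit{Global theory of one-frequency Schr\"odinger
operators}. Acta Math.\ \textbf{215}, 1--54 (2015)

\bibitem{AFK} A.~Avila, B.~Fayad and R.~Krikorian, \textit{A KAM scheme for
$SL(2,\R)$ cocycles with Liouvillean frequencies}. Geom.\ Funct.\ Anal.\
\textbf{21}, 1001--1019 (2011)

\bibitem{AK} A.~Avila and R.~Krikorian, \textit{Monotonic cocycles}. Invent.\
Math.\ \textbf{202}, 271--331 (2015)

\bibitem{ALSZ} A.~Avila, Y.~Last, M.~Shamis and Q.~Zhou, \textit{On the
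abominable properties of the almost Mathieu operator with well-approximated
frequencies}. Duke Math.\ J.\ \textbf{173}, 603--672 (2024)

\bibitem{BJK} S.~Becker, S.~Jitomirskaya and I.~Krasovsky, \textit{Critical
almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff
dimension of the spectrum}. arXiv:1909.04429 (first version by S.~Jitomirskaya
and I.~Krasovsky)

\bibitem{BJK2} S.~Becker, S.~Jitomirskaya and I.~Krasovsky, \textit{Hidden
singularity and fractal dimensions for extended Harper operators}.
arXiv:2610.35822

\bibitem{Br} L.~G.~Brown, \textit{Lidski\u\i's theorem in the type II case}, in
Geometric methods in operator algebras (Kyoto, 1983), Pitman Res.\ Notes Math.\
\textbf{123}, 1--35 (1986)

\bibitem{FaK} T.~Fack and H.~Kosaki, \textit{Generalized $s$-numbers of
$\tau$-measurable operators}. Pacific J.\ Math.\ \textbf{123}, 269--300 (1986)

\bibitem{FK} B.~Fuglede and R.~V.~Kadison, \textit{Determinant theory in finite
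factors}. Ann.\ of Math.\ \textbf{55}, 520--530 (1952)

\bibitem{HLQZ} B.~Helffer, Q.~Liu, Y.~Qu and Q.~Zhou, \textit{Positive Hausdorff
dimensional spectrum for the critical almost Mathieu operator}. Commun.\ Math.\
Phys.\ \textbf{368}, 369--382 (2019)

\bibitem{He} M.~Herman, \textit{Une m\'ethode pour minorer les exposants de
Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme
d'Arnold et de Moser sur le tore de dimension 2}. Comment.\ Math.\ Helv.\
\textbf{58}, 453--502 (1983)

\bibitem{La} Y.~Last, \textit{Zero measure spectrum for the almost Mathieu
operator}. Commun.\ Math.\ Phys.\ \textbf{164}, 421--432 (1994)

\bibitem{LS} Y.~Last and M.~Shamis, \textit{Zero Hausdorff dimension spectrum for
the almost Mathieu operator}. Commun.\ Math.\ Phys.\ \textbf{348}, 729--750
(2016)

\bibitem{LW} Y.~Last and M.~Wilkinson, \textit{A sum rule for the dispersion
relations of the rational Harper's equation}. J.~Phys.\ A \textbf{25}, 6123--6133
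(1992)

\bibitem{Ma} P.~Mattila, Geometry of sets and measures in Euclidean spaces.
Cambridge: Cambridge University Press 1995

\bibitem{QW} Y.~Qu and P.~Wang, \textit{Almost sure lower bound for the Hausdorff
dimension of the spectrum of critical AMO}. arXiv:2611.33930

\bibitem{SS} E.~Sorets and T.~Spencer, \textit{Positive Lyapunov exponents for
Schr\"odinger operators with quasi-periodic potentials}. Commun.\ Math.\ Phys.\
\textbf{142}, 543--566 (1991)

\end{thebibliography}
\end{document}
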